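# Multiple recurrence and convergence along random sequences at the sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Select each positive integer $n$ independently with probability $\sigma_n$, where $\sigma_n$ is non-increasing and $n\sigma_n\to\infty$. We prove that almost surely the selected integers can serve as common differences in Szemerédi's theorem, for progressions of every length, and that the associated multiple ergodic averages converge in the mean. This proves two conjectures of Frantzikinakis, Lesigne and Wierdl. The main step is deterministic: a weakly mixing extension is weakly mixing of all orders along every equidistributed sequence.

## 1. Introduction

A *system* is an invertible measure preserving transformation $T$ of a standard probability space, not necessarily ergodic. We write $Tf=f\circ T$.

Let $1\ge\sigma_1\ge\sigma_2\ge\cdots$. Select each $n$ independently with probability $\sigma_n$, and let $a_1<a_2<\cdots$ be the selected integers. Frantzikinakis, Lesigne and Wierdl [FLW2] conjectured that if $n\sigma_n\to\infty$, then almost surely $(a_n)$ is good for $\ell$-fold recurrence and for $\ell$-fold mean convergence, for every $\ell$. The case $\ell=1$ is due to Boshernitzan [Bo]. Convergence fails for $\sigma_n=1/n$ [JLW].

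For $\ell\ge2$ and $\sigma_n=n^{-a}$, the conjectures predict that every $a<1$ works. The known ranges were as follows.

| Range | Source |
|---|---|
| $a<2^{1-\ell}$ | Christ [C]; [FLW1] |
| $a<1/(\ell+1)$ | [FLW2] |
| $a<2/(\ell+1)$, recurrence | Briët–Dvir–Gopi [BDG]; Briët–Castro-Silva [BC] |
| $a<c/\log\log(\ell+1)$, recurrence | Dahia [D] |

We prove both conjectures.

**Theorem 1.** If $n\sigma_n\to\infty$, then almost surely the following hold for every $\ell$.

(a) For every system and all bounded $f_1,\dots,f_\ell$,
$$\lim_{N\to\infty}\frac1N\sum_{n\le N}\prod_{j=1}^\ell T^{ja_n}f_j=\lim_{N\to\infty}\frac1N\sum_{n\le N}\prod_{j=1}^\ell T^{jn}f_j\quad\text{in }L^2 .$$

(b) Every set of integers of positive upper density contains a progression $m,m+a_n,\dots,m+\ell a_n$.

Call a sequence $(\mu_N)$ of probability measures on $\mathbb Z^t$ *equidistributed* if $\hat\mu_N(\theta)\to0$ for every nonzero $\theta\in\mathbb T^t$. Theorem 1 comes from the following transference principle, which has no growth or regularity hypothesis.

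**Theorem 2.** Let $(\mu_N)$ be equidistributed, and let $L_1,\dots,L_\ell:\mathbb Z^t\to\mathbb Z$ be distinct nonzero linear forms. Suppose that in every ergodic nilsystem, for all bounded $f_j$,
$$\mathbb E_{n\sim\mu_N}\prod_jT^{L_jn}f_j-\mathbb E_{n\in[N]^t}\prod_jT^{L_jn}f_j\to0\quad\text{in }L^2 .$$
Then the same holds in every system.

**Corollary 3.** (a) Let $b_1,\dots,b_\ell$ be integer sequences. The averages $\frac1N\sum_{n\le N}\prod_jT^{b_j(n)}f_j$ converge in $L^2$ to $\prod_j\int f_j$, for all ergodic systems and bounded $f_j$, if and only if
$$\frac1N\sum_{n\le N}e^{2\pi i\sum_jb_j(n)\theta_j}\to0\quad\text{for all nonzero }\theta\in\mathbb T^\ell .$$

(b) If $\sigma_n\to0$ and $n\sigma_n\to\infty$, then almost surely this holds for the pair $(n,a_n)$.

Part (a) removes the seminorm hypothesis from Frantzikinakis's joint ergodicity criterion [Fr]. Part (b) was known, with pointwise convergence, for $a<1/14$ [FLW1] and $a<1/2$ [FLW2].

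All of these results rest on the next one.

**Theorem 4.** Let $(\mu_N)$ be equidistributed, let $L_1,\dots,L_k:\mathbb Z^t\to\mathbb Z$ be distinct linear forms, and let $X\to B$ be a weakly mixing extension. If the $f_j$ are bounded and $\mathbb E(f_j|B)=0$ for some $j$, then
$$\mathbb E_{n\sim\mu_N}\Big\|\mathbb E\Big(\prod_jT^{L_jn}f_j\,\Big|\,B\Big)\Big\|_2^2\to0 .$$

**Scope.** The results concern one transformation and mean convergence. They do not settle the finitary problem treated in [BDG, BC, D], where the dense subset of $[N]$ may change with $N$.

**Method.** We apply a limit of off-diagonal joinings to itself, which gives a $k\times k$ grid. After the base is enlarged, the grid forces any failure of Theorem 4 to come from exact linear relations among characters, as in Ledrappier's example. Equidistribution then rules out such relations.

The enlargement adapts Austin's sated extensions [A], and is suggested by the use of independent parameters in Hrushovski's group configuration. Section 5 is a measurable relative of the Bruck–Murdoch–Toyoda theorem on medial quasigroups. The finite generation argument in Section 6 is in the spirit of Bieri and Strebel [BS]. For earlier work on pairwise independent joinings, see [JR].

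## 2. Background

An extension $X\to B$ is *weakly mixing* if all invariant functions on $X\times_BX$ are $B$-measurable. Its fibre probability spaces are written $X_b$. We use the following facts.

**(FZ)** [Fu, Z] Weakly mixing extensions are preserved by base change, relative products and increasing limits. Every extension factors as $X\to\bar B\to B$, with $X\to\bar B$ weakly mixing and $\bar B\to B$ distal. A distal and a weakly mixing extension of $B$ are relatively independent over $B$ in any common extension. An ergodic distal extension is a transfinite tower of isometric extensions.

**(HK)** [HK, L2] An ergodic system has a factor $Z_\infty$, an inverse limit of nilsystems, with the following property. For distinct nonzero linear forms $L_j$, the averages of $\prod_jT^{L_jn}f_j$ along any Følner sequence converge in $L^2$, and the limit is zero if some $\mathbb E(f_j|Z_\infty)=0$.

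The $k$-fold self-joinings of a system form a compact metrizable space under convergence on product functions.

## 3. Deductions from Theorem 4

**Proof of Theorem 2.** We may assume that $X$ is ergodic. Let $\Lambda_1,\dots,\Lambda_k$ be the forms $0$, $L_jn$, $L_jn'$ on $\mathbb Z^{2t}$. Average the law of $(T^{\Lambda_j}x)_j$ over $\mu_N\times\mu_N$, and let $\lambda$ be a limit point. Let $\lambda^*$ be the corresponding Cesàro limit. It suffices to prove $\lambda=\lambda^*$, since this gives both weak convergence of the averages and convergence of their norms.

By hypothesis the two joinings agree on $Z_\infty$. By (HK), $\lambda^*$ is relatively independent over $Z_\infty^k$. Its invariant functions are also $Z_\infty^k$-measurable. Indeed, the squared norm of the projection of $\bigotimes f_j$ to the invariant functions is a Følner limit of correlations for the distinct forms $\Lambda_j$, $\Lambda_j+h$, so (HK) applies.

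Suppose the joinings agree on a factor $Y\supseteq Z_\infty$. Let $Y'=Y\times G/H$ be an isometric extension of $Y$ inside $X$. Starting from $\lambda$ on $Y'^k$, replace each fibre coordinate by a uniform random point of the $\delta$-ball around it, in an invariant metric. The result is an invariant measure with bounded density with respect to $\lambda^*$. This density is invariant, hence $Y^k$-measurable, hence equal to $1$. Letting $\delta\to0$ shows that the joinings agree on $Y'$.

Agreement passes to increasing limits. By (FZ), the joinings therefore agree on a factor over which $X$ is weakly mixing. By Theorem 4 both are relatively independent over that factor. ∎

**Proof of Theorem 1.** Let $\xi_n$ be the indicator that $n$ is selected, and let $W_N=\sum_{n\le N}\sigma_n$. Then $W_N/\log N\to\infty$.

Every nilsequence $\psi(n)=F(g^nx)$ can be realized on a nilmanifold $G/\Gamma$ with $G$ connected and simply connected [L1]. Up to isomorphism there are countably many of these. Fix one, a Lipschitz function $F$, and a compact set of $g$. The group law is polynomial, so the resulting sequences $(\psi(n))_{n\le N}$ have a $1/N$-net of size $N^{O(1)}$ in the supremum norm. Bernstein's inequality and the Borel–Cantelli lemma give, almost surely,
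$$\sum_{n\le N}(\xi_n-\sigma_n)\psi(n)=o(W_N)$$
for all of them. By countability and approximation, this holds almost surely for all nilsequences at once.

Nilsequences have Cesàro means and $\sigma_n$ is non-increasing. So partial summation shows that $\psi(a_n)$ and $\psi(n)$ have the same mean. Taking $\psi(n)=e^{2\pi in\theta}$, and $\psi(n)=\prod_jf_j(g^{jn}x)$ with $f_j$ continuous, verifies the hypotheses of Theorem 2. This proves (a). Part (b) follows from Furstenberg's multiple recurrence theorem and correspondence principle [Fu]. ∎

**Proof of Corollary 3.** In (a), necessity follows from rotations. Sufficiency for ergodic nilsystems is [Fr, Corollary 1.4]. Now apply Theorem 2 to the coordinate forms on $\mathbb Z^\ell$.

In (b), only $\theta_2\ne0$ needs attention. Put $S_m=\xi_1+\dots+\xi_m$ and $z_m=e^{2\pi i(S_{m-1}\theta_1+m\theta_2)}$. We need $\sum_{m\le N}\xi_mz_m=o(W_N)$. The martingale Bernstein inequality and a net give $\sum_{m\le N}(\xi_m-\sigma_m)z_m=o(W_N)$ almost surely, uniformly in $\theta$. Partial summation gives
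$$\sum_{m\le N}\sigma_mz_m=O_{\theta_2}\Big(1+\sum_{m\le N}\sigma_m\xi_m\Big)=o(W_N).\qquad∎$$

## 4. The grid

The rest of the paper proves Theorem 4 by induction on $k$. The case $k=1$ is trivial. Subtracting $L_1$ from every form, we assume $L_1=0$.

The squared norm in Theorem 4 equals $\int\prod_jT^{L_jn}(f_j\otimes\bar f_j)$ on $X\times_BX$. For $k=2$, the spectral theorem shows that its $\mu_N$-averages have the same limit as its Cesàro averages. That limit is zero by weak mixing.

Let $k\ge3$. Assume the theorem for fewer forms, and suppose that it fails for $k$ forms.

For any system $X$, let $\lambda_X^n$ be the law of $(T^{L_1n}x,\dots,T^{L_kn}x)$. Put
$$\lambda_X=\lim_N\mathbb E_{n\sim\mu_N}\lambda^n_X,$$
using the same nonprincipal ultrafilter for all systems. Replace the counterexample by its relative square and choose the ultrafilter suitably. We obtain a weakly mixing extension $X\to B$ and functions with
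$$\mathbb E(f_j|B)=0\text{ for some }j,\qquad\int f_1\otimes\dots\otimes f_k\,d\lambda_X\ne0.\tag{1}$$

An *enlargement* of $(X,B)$ is a pair $(X',B')$ in which $X'$ extends $X$, and $B'\supseteq B$ is a factor of $X'$ relatively independent of $X$ over $B$. Enlargements compose and preserve (1). For $S\subseteq[k]$, let $\mathcal F_S(X,B)$ be the σ-algebra on $X^k$ generated by $B^k$ and the coordinates $x_j$, $j\in S$.

**Lemma 5.** The pair $(X,B)$ can be chosen so that for every enlargement, every $S$ and every $\phi\in L^2(\lambda_X)$,
$$\mathbb E_{\lambda_{X'}}(\phi\,|\,\mathcal F_S(X',B'))=\mathbb E_{\lambda_X}(\phi\,|\,\mathcal F_S(X,B)).$$

*Proof.* The norm of the left side is at most $\|\phi\|_2$ and does not decrease under further enlargement. By (FZ), replacing $B'$ by $\bar B'$ turns any enlargement into a weakly mixing one.

Build a sequence of weakly mixing enlargements. At stage $r$, treat one pair $(\phi,S)$, bringing this norm within $2^{-r}$ of its supremum over all enlargements of the current pair. Let $\phi$ range over countable dense sets from all stages, and treat each $(\phi,S)$ infinitely often.

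The inverse limit is weakly mixing by (FZ), and it enlarges every stage. No enlargement of it increases any of the norms. Since the σ-algebras are nested, the conditional expectations agree. ∎

Fix such a pair and disintegrate $\lambda_X=\int\lambda_{\mathbf b}\,d\lambda_B(\mathbf b)$. By the induction hypothesis, $\lambda_{\mathbf b}$ is a coupling of $X_{b_1},\dots,X_{b_k}$ in which any $k-1$ coordinates are independent.

Let $W$ be the system $(X^k,\lambda_X)$, and factor it as $W\to C\to B^k$ according to (FZ). Any $k-1$ coordinates, together with $B^k$, generate a weakly mixing extension of $B^k$. That extension is relatively independent of $C$. So the fibre measures $\lambda_c$, $c\in C$, are also $(k-1)$-wise independent couplings of the $X_{b_i}$.

The *grid* is $(W^k,\lambda_W)$. Write $x_{ij}$ for the $i$-th coordinate of the $j$-th copy of $W$, and $b_{ij}$ for its image in $B$. Every row and every column has law $\lambda_X$. Let $\mathbf b_i=(b_{ij})_j$ be the base of row $i$, and let $c_j\in C$ be the image of column $j$. The grid has three properties.

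**(G1)** $\mathbf b_i$ and $c_j$ are conditionally independent given $b_{ij}$.

Under $\lambda_C^n$, the row $\mathbf b_i$ is a function of $b_{ij}$. Hence $\mathbb E[\Phi(c_j)\Theta(\mathbf b_i)]=\mathbb E[\mathbb E(\Phi|b_{ij})\Theta(\mathbf b_i)]$. This identity passes to averages and limits.

**(G2)** Given $c_1,\dots,c_k$, column $j$ has law $\lambda_{c_j}$, and any $k-1$ columns are independent.

This is the induction hypothesis for $W\to C$.

**(G3)** Given $c_1,\dots,c_k$, for $I\subsetneq[k]$ and $S\subseteq[k]$,
$$\mathbb E\Big(\prod_{i\in I}\phi_i(\text{row }i)\,\Big|\,\text{columns in }S\Big)=\prod_{i\in I}\mathbb E_{\lambda_{\mathbf b_i}}(\phi_i\,|\,x_{ij},\ j\in S).$$

To see this, fix $i\in I$ and regard $W$ as an extension of $X$ through coordinate $i$. Let $B'$ be generated by $C$ and the coordinates in $I\setminus\{i\}$. Then $(W,B')$ is an enlargement, and Lemma 5 lets us split off the factor $\phi_i$. Repeat with the remaining factors.

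## 5. The couplings are algebraic

Let $\mathcal U_b$ be the group of unimodular functions on $X_b$ modulo constants, written additively. A *relation* of a coupling is a tuple $(m_1,\dots,m_k)\in\prod_i\mathcal U_{b_i}$ whose product is almost everywhere constant. For a $(k-1)$-wise independent coupling, any one entry of a relation determines the others.

Let $M^j_{\mathbf b}$ be the group of $j$-th entries of relations of $\lambda_{\mathbf b}$. On $L^2(X_{b_j})$ define
$$P^j_{\mathbf b}f=\mathbb E_{\lambda_{\mathbf b}}(f(x_j)\,|\,x_l,\ l\ne j),\qquad Q^j_{\mathbf b}=(P^j_{\mathbf b})^*P^j_{\mathbf b}.$$

**Lemma 6.** (a) For almost every $\mathbf b$, the group $M^j_{\mathbf b}$ is orthonormal, and $Q_{\mathbf b}^j$ is the projection onto its closed span.

(b) For almost every $(c_1,\dots,c_k)$, each relation $(m_i)$ of $\lambda_{c_j}$ satisfies one of the following:

- $m_i\perp M^j_{\mathbf b_i}$ for all $i$;
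- it is column $j$ of a $k\times k$ array whose rows are relations of $\lambda_{\mathbf b_1},\dots,\lambda_{\mathbf b_k}$ and whose columns are relations of $\lambda_{c_1},\dots,\lambda_{c_k}$.

*Proof.* Fix $j$ and condition on $c_1,\dots,c_k$. Regard $\kappa=\lambda_{c_j}$ as a multilinear form. Write $P_i,Q_i$ for $P^j_{\mathbf b_i},Q^j_{\mathbf b_i}$, acting in slot $i$, and put $Q_I=\prod_{i\in I}Q_i$. We use the following observation twice.

**(S)** *Let $g\in L^\infty(X_{b_{jj}})$ depend only on $\mathbf b_j$ and on auxiliary independent randomness. If almost surely $\kappa$ vanishes whenever $g$ is in slot $j$, then $Q_jg=0$ almost surely.*

Indeed, use (G1) and average over $c_j$ with its image in $B^k$ fixed. This gives $Q^j_{\mathbf b}g=0$ for almost every $\mathbf b$ with $j$-th coordinate $b_{jj}$. So $g$ lies in the kernel of $\mathbb E(Q^j_{\mathbf b}|b_j=b_{jj})$. By positivity and separability, almost every $Q^j_{\mathbf b}$ vanishes on the whole of this kernel.

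*Step 1: $Q$ is a projection.* Let $\emptyset\ne I\subsetneq[k]$. Apply (G3) first with $S=[k]\setminus\{j\}$ to the rows outside $I$, and then with $S=\{j\}$ to the rows in $I$:
$$\mathbb E\prod_iP_if_i=\mathbb E\prod_{i\in I}P_if_i\prod_{i\notin I}f_i(x_{ij})=\kappa Q_I(f_1,\dots,f_k).$$
The left side does not depend on $I$. Since $k\ge3$, we get $\kappa Q_i=\kappa Q_{i'}=\kappa Q_iQ_{i'}$ for $i\ne i'$. Composing with $Q_i$ gives
$$\kappa Q_i^2=\kappa Q_i=\kappa Q_I\quad\text{for every nonempty }I\subseteq[k].\tag{2}$$

By (S), $Q_j(Q_j^2-Q_j)=0$. So almost every $Q^j_{\mathbf b}$ is a projection. Its range is $L^2(Y^j_{\mathbf b})$, where $Y^j_{\mathbf b}$ is the σ-algebra of events of $x_j$ that are determined by the other coordinates. The value of $\lambda_{\mathbf b}$ on a product function is unchanged when any factor is projected to its $Y^j_{\mathbf b}$.

*Step 2: translations commute.* Fix $j'\ne j$, and let $\eta$ denote the other $k-2$ coordinates under $\lambda_{\mathbf b}$. By Step 1, given $\eta$, each of $Y^j_{\mathbf b}$ and $Y^{j'}_{\mathbf b}$ determines the other. So there is a measure algebra isomorphism $\varphi_\eta$ between them such that $f(x_j)=(\varphi_\eta f)(x_{j'})$ for $Y^j_{\mathbf b}$-measurable $f$. For independent $\eta,\eta'$, call the automorphism $\varphi_{\eta'}^{-1}\varphi_\eta$ of $Y^j_{\mathbf b}$ a *translation*.

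In the grid, let $(\eta_i)_i$ be the entries outside columns $j,j'$. For $Y^j_{\mathbf b_i}$-measurable $f_i$, (G2) gives almost surely
$$\kappa(f_1,\dots,f_k)=\lambda_{c_{j'}}(\varphi_{\eta_1}f_1,\dots,\varphi_{\eta_k}f_k).$$
Resample $(\eta_i,\eta_{i'})$ conditionally on the other $\eta_l$. By (G3) with $S=\emptyset$, the old and new values of $\eta_i$ are independent. Comparing the two identities gives:

**(T)** *For almost every translation $\gamma$ in slot $i$, and each $i'\neq i$, there is an automorphism $\gamma'$ in slot $i'$ such that $(\gamma,\gamma')$ preserves $\kappa$ on $\bigotimes_lY^j_{\mathbf b_l}$.*

Take two independent translations $\gamma,\tilde\gamma$ in slot $j$, possibly defined with different $j'$. Apply (T) to them with two different values of $i'$. The commutator of the two resulting symmetries acts in slot $j$ alone.

So for bounded $Y^j_{\mathbf b_j}$-measurable $f$, the form $\kappa$ annihilates $g=[\gamma,\tilde\gamma]f-f$. By (2), the functions in the other slots may be arbitrary. Then (S) gives $g=Q_jg=0$. Thus, for almost every $\mathbf b$, the supports of the laws of the translations generate an abelian group $G$.

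*Step 3: proof of (a).* Fix a typical $\eta'$. For bounded $w$, the operator
$$K_w=\int w(\eta)\,\varphi_{\eta'}^{-1}\varphi_\eta\,d\eta$$
commutes with $G$. It has a bounded kernel, because $x_j$ and $x_{j'}$ are independent, so it is compact. The $K_w$ have no common nonzero null vector. Hence $G$ has pure point spectrum on $L^2(Y^j_{\mathbf b})$.

The action of $G$ is ergodic, since $K_1f=\int f$. Its eigenfunctions, modulo constants, therefore form a group of unimodular functions that is an orthonormal basis.

If $\chi$ is an eigenfunction, then $\varphi_\eta\chi$ is a scalar multiple of $\varphi_{\eta'}\chi$. So $P^j_{\mathbf b}\chi$ is a function of $x_{j'}$ times a function of $\eta$. This holds for every $j'$, so $P^j_{\mathbf b}\chi$ is a product function and $\chi\in M^j_{\mathbf b}$. Conversely, each element of $M^j_{\mathbf b}$ is clearly an eigenfunction.

*Step 4: proof of (b).* Represent the relation by functions with $\prod_i\chi_i=1$. By pairwise independence,
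$$\kappa Q_i(\chi_1,\dots,\chi_k)=\|Q_i\chi_i\|^2,\qquad\kappa Q_iQ_{i'}(\chi_1,\dots,\chi_k)=\|Q_i\chi_i\|^2\|Q_{i'}\chi_{i'}\|^2 .$$
By (2), the norms $\|Q_i\chi_i\|$ are all $0$ or all $1$. If they are $0$, the first alternative holds.

Suppose they are $1$. By (T), $(\gamma\chi_i/\chi_i)(\gamma'\chi_{i'}/\chi_{i'})=1$. The two factors are independent, so each is constant. Thus $\chi_i$ is an eigenfunction, that is, $m_i\in M^j_{\mathbf b_i}$.

Complete each $m_i$ to a relation of its row. The product of all entries outside column $j$ is then constant. Those $k-1$ columns are independent by (G2), so the product in each column is constant. ∎

By (1) and Lemma 6(a), $M^1_{\mathbf b}\ne0$ with positive probability.

## 6. A lemma on linear relations

This section is independent of Sections 4 and 5, except that we keep $L_1=0$.

Call $D\subseteq\mathbb Z^t$ *large* if $\limsup\nu_N(D)>0$ for some equidistributed $(\nu_N)$. In any group compactification of $\mathbb Z^t$, the closure of $D$ has Haar measure at least this upper limit. Each hyperplane $\{(L_i-L_j)n=\text{const}\}$ has $\nu_N$-measure tending to $0$.

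Finite nonempty subsets $V_1,\dots,V_k$ of an abelian group are *matched* if they have enumerations $V_j=\{m_{j,1},\dots,m_{j,s}\}$ with $\sum_jm_{j,r}=0$ for every $r$.

Fix a point $\theta$ of a finite-dimensional torus, with the Euclidean metric, and put $U(\rho)=\{y\in\mathbb Z:\|y\theta\|<\rho\}$. Take $\rho<1/10$ so small that, within distance $2\rho$ of $0$, the closure of $\mathbb Z\theta$ coincides with a linear subspace $E$. For $n\in\mathbb Z^t$ write $n\theta=(n_1\theta,\dots,n_t\theta)$.

**Lemma 7.** Let $V_j(y)$, for $j\le k$ and $y\in\mathbb Z$, be finite subsets of an abelian group, and let $D$ be large. Assume:

(i) For each $a\in U(\rho)$ there is an injective homomorphism $\tau_a$, defined on a subgroup containing all $V_j(y)$ with $y\in U(\rho)$, such that $\tau_aV_j(y)=V_j(y+a)$ for these $y$.

(ii) For $n\in D$ we have $\max_j|L_j|\,\|n\theta\|<\rho/1000$, and the sets $V_j(y+L_jn)$, $j\le k$, are matched for every $y\in U(\rho/2)$.

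Then for all large $N$ there are $\gg N^k$ pairs $(y,h)\in[-2N,2N]\times[-2N,2N]^{k-1}$ with
$$0\in\sum_{\iota\in\{0,1\}^{k-1}}(-1)^{|\iota|}V_1(y+\iota\cdot h).\tag{3}$$

*Proof.* By (i) and (ii), the sets $V_j(y)$ with $y\in U(\rho)$ have a common size $s$.

*Step 1: the group $M'$ generated by all $V_j(y)$, $y\in U(\rho/5)$, is finitely generated.*

Pass to a large subset of $D$ on which the integers $L_jn$ occur in a fixed strict order. Write $i\prec j$ if $L_in<L_jn$. Let $D^H$ consist of the $n\in D$ for which all gaps between these integers exceed $H$. The closed set
$$F=\bigcap_H\overline{D^H\theta}\subseteq E^t$$
has positive measure. Let $z$ be a Lebesgue density point of $F$.

Fix a small $\epsilon>0$. Because $z$ is a density point, each $D^H$ contains a finite *net*: a set that contains, for each $j$ and each $\zeta\in E$ with $|\zeta|\le1$, an element $n$ with
$$\big|(L_i-L_j)(n\theta-z-2\epsilon L_j\otimes\zeta)\big|\le\epsilon\quad\text{for all }i .$$

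Put $\rho_j=\rho/4+\epsilon|L_j|^2$ and $K_j=\{y:\|y\theta-L_jz\|\le\rho_j\}$. Then $U(\rho/5)\subseteq K_j\subseteq U(\rho/2)$.

Let $y\in K_j$ and write $y\theta=L_jz+\rho_j\zeta$. Choose the corresponding $n$ from any net, and set $y_i=y+(L_i-L_j)n$. Then $y_i\theta-L_iz$ is within $\epsilon$ of
$$\big(\rho_j+2\epsilon\langle L_i-L_j,L_j\rangle\big)\zeta=\big(\rho_i-\epsilon|L_i-L_j|^2\big)\zeta .$$
So $y_i\in K_i$ for all $i\ne j$. By (ii), $V_j(y)$ lies in the group generated by the sets $V_i(y_i)$, $i\ne j$.

Now go through the indices $j$ in the order $\prec$, choosing an integer $h_j$ and then a net $D_j$:

- take $h_j>h_i+(L_j-L_i)n$ for all $i\prec j$ and $n\in D_i$;
- take $D_j\subseteq D^H$, where $H>h_j-h_i$ for all $i\prec j$.

Use $D_j$ when rewriting $V_j(y)$. Then $y_i-h_i<y-h_j$ for all $i\neq j$, and $|y_i-y|$ is bounded. By repeated rewriting, the sets $V_j(y)$ with $y\in K_j$, $y\ge0$, lie in a finitely generated group. Reversing the order handles $y\le0$. Subgroups of finitely generated abelian groups are finitely generated, so Step 1 follows.

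*Step 2: continuity modulo $q$.* Fix $q\ge1$. For $a\in U(\rho/100)$, the map $\tau_a$ sends the finitely generated group $\langle V_j(y):j\le k,\ y\in U(\rho/6)\rangle$ into $M'$. There are finitely many such homomorphisms modulo $qM'$. So one of them occurs for all $a$ in a set $A$ of positive upper density.

For $a,a'\in A$ and $y-a'\in U(\rho/6)$, this gives $V_j(y)\equiv V_j(y+a-a')$. Applying it twice,
$$V_j(y+w)\equiv V_j(y)\pmod{qM'}\qquad\text{for }y\in U(\rho/10),\ w\in A-A+A-A .\tag{4}$$
By Bogolyubov's theorem [Fø], $A-A+A-A$ contains a Bohr neighbourhood $O_q$ of $0$. We may take $O_q\subseteq U(\rho/1000)$.

*Step 3: from $D$ to a set of positive density.* Let $Z^*$ be a metrizable group compactification of $\mathbb Z$ in which each $O_q$ is the preimage of a neighbourhood of $0$. The closure $F^*$ of $D$ in $(Z^*)^t$ has positive measure. By the ergodic theorem, there is $z^*$ for which
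$$D^*=\{d\in\mathbb Z^t:z^*+d\in F^*\}$$
has positive density.

Choose $n_q\in\mathbb Z^t$ sufficiently close to $z^*$. Then for every $d\in D^*$ there is $n\in D$ with $L_j(n_q+d-n)\in O_q$ for all $j$. By (ii) and (4),
$$0\in\sum_jV_j(y+L_jn_q+L_jd)\pmod{qM'}\qquad\text{for }y\in U(\rho/20),\ d\in D^* .\tag{5}$$
Note that $D^*$ does not depend on $q$.

Given $N$, use Step 1 to choose $q$ so that $qM'$ contains no nonzero signed sum of $2^{k-1}$ elements from the sets $V_1(y)$, $y\in U(\rho/5)\cap[-N,N]$. For a character $\xi$ of $M'/qM'$, put
$$F_j(y)=\sum_{m\in V_j(y+L_jn_q)}\xi(m)$$
if $|y|\le N$ and $y+L_jn_q\in U(\rho/5)$, and put $F_j(y)=0$ otherwise. View these as functions on $\mathbb Z/p\mathbb Z$, with $p\in[10N,20N]$ prime.

Averaging over $\xi$ counts zero sums. So (5) and the generalized von Neumann inequality give
$$1\ll\mathbb E_\xi\,\mathbb E_{y,d}\prod_jF_j(y+L_jd)\le s^{k-1}\,\mathbb E_\xi\|F_1\|_{U^{k-1}},$$
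uniformly in large $N$. Hence $\mathbb E_\xi\|F_1\|_{U^{k-1}}^{2^{k-1}}\gg1$. Expanding the Gowers norm gives $\gg N^k$ solutions of (3) modulo $qM'$. By the choice of $q$, they are exact solutions. ∎

## 7. End of the proof of Theorem 4

We return to the setting of Section 5 and construct sets that satisfy the hypotheses of Lemma 7.

### 7.1. An ergodic base

Let $\mathcal I$ be the invariant σ-algebra of $B$. It is also a factor of $X$ and of $C$. For bounded $f_j$ on either system, the functions $\mathbb E_{n\sim\mu_N}\mathbb E(\prod_jT^{L_jn}f_j|\mathcal I)$ converge weakly along the ultrafilter.

By Mazur's lemma and diagonalization, we may replace the $\mu_N$ by convex combinations of later terms so that this convergence holds almost everywhere, for countable dense families of $f_j$. The new sequence is still equidistributed.

Condition on a typical ergodic component of $B$ in which $M^1_{\mathbf b}\neq0$ with positive probability. From now on $B$ is ergodic, and $\lambda_X,\lambda_C$ are ordinary limits. Weak mixing of $X\to B$, property (G1) and Lemma 6 remain true. Lemma 5 is no longer needed.

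Let $L_2(\mathbb Z^t)=g\mathbb Z$ with $g>0$. By the spectral theorem, the law of $(b_1,b_2)$ under $\lambda_B$ is the relative product over the $T^g$-invariant sets. It therefore has density at most $g$ with respect to product measure.

### 7.2. Operators on characters

Let $M_b$ consist of the $m\in\mathcal U_b$ that, for some $j$, belong to $M^j_{\mathbf b}$ with positive probability given $b_j=b$. We claim that $M_b$ is countable and that $M^j_{\mathbf b}\subseteq M_{b_j}$ almost surely.

Take $\mathbf b,\mathbf b^{(1)},\mathbf b^{(2)},\dots$ conditionally independent with $j$-th coordinate $b$. By separability, $Q^j_{\mathbf b}$ is almost surely in the strong closure of the $Q^j_{\mathbf b^{(r)}}$. So each $m\in M^j_{\mathbf b}$ fails to be orthogonal to some $M^j_{\mathbf b^{(r)}}$. By (G1) and Lemma 6(b) at position $(j,j)$, it belongs to that group. Fixing a typical sequence $(\mathbf b^{(r)})$ proves the claim.

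By the Lusin–Novikov theorem, $\Omega=\{(b,m):0\ne m\in M_b\}$ is a countable disjoint union of graphs of measurable partial sections. Give $\Omega$ counting measure on the fibres. The transformation $T$ acts on $\Omega$ and carries relations to relations.

For $u\in L^1(\Omega)$ define
$$\mathcal Au(b,m)=\mathbb E\big(u(b_2,m_2)\,\big|\,b_1=b\big).$$
The expectation is over $c\in C$ with image $(b_1,\dots,b_k)$. The tuple $(m,m_2,\dots,m_k)\in\prod_i M_{b_i}$ is the relation of $\lambda_c$ beginning with $m$, and the integrand is $0$ if there is none. The operator $\mathcal A$ is a contraction of $L^1(\Omega)$, and the density bound gives
$$\|\mathcal Au\|_\infty\le g\|u\|_1.\tag{6}$$

Take a limit point $\Pi$ of the distributions of $\lambda^n_C$, $n\sim\mu_N$. Then $\lambda_C=\int\omega\,d\Pi(\omega)$, and each $\omega$ in the support of $\Pi$ is a limit of joinings $\lambda_C^n$. Under $\omega$, all rows $\mathbf b_i$ have the same law $\omega_B$, and (G1) holds. For $\Pi$-almost every $\omega$, Lemma 6 holds $\omega$-almost everywhere.

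For nonzero $m\in M_{b_i}$, put $R^{ij}_{\mathbf b}u(m)=u(b_j,m_j)$ if $\lambda_{\mathbf b}$ has a relation with $m_i=m$. Put $R^{ij}_{\mathbf b}u(m)=0$ otherwise. Define contractions of $L^1(\Omega)$ by
$$R^{ij}_\omega u(b,m)=\mathbb E_{\omega_B}\big(R^{ij}_{\mathbf b}u(m)\,\big|\,b_i=b\big).$$

**Lemma 8.** For almost every $\omega$ and every $u\in L^1(\Omega)$, we have, for $\omega_B$-almost every $\mathbf b$ and all $m$,
$$R^{ij}_{\mathbf b}\mathcal Au(m)=\mathcal AR^{ij}_\omega u(b_i,m).$$

*Proof.* We first show that under $\omega$, for bounded $\Phi$ and $\Psi$,
$$\mathbb E\big(\Phi(c_i)\Psi(\mathbf b_2)\,\big|\,\mathbf b_1\big)=\mathbb E\big(\Phi(c_i)\psi(b_{2i})\,\big|\,b_{1i}\big),\qquad\psi=\mathbb E_{\omega_B}(\Psi|b_i).\tag{7}$$
The operator $Kf=\mathbb E(\Phi(c_i)f(b_{2i})|b_{1i})$ has a bounded kernel, so it is compact. Let $\Psi$ and $\Theta$ be product functions. Under $\lambda^n_C$ we can write $\Psi(\mathbf b_2)=\Psi_n(b_{2i})$ and $\Theta(\mathbf b_1)=\Theta_n(b_{1i})$. The integral of $\Phi\Psi\Theta$ is then $\int\Theta_n\,K\Psi_n$. As $\lambda_C^n\to\omega$, we have $\Psi_n\to\psi$ weakly, so $K\Psi_n\to K\psi$ in norm. This proves (7).

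Now start with $m$ at position $(1,i)$ and follow relations to position $(2,j)$. One route runs along row 1 and then column $j$. The other runs along column $i$ and then row 2. By Lemma 6(b), either both routes are undefined or they have the same endpoint.

Evaluate $u\ge0$ at that endpoint and condition on $\mathbf b_1$. By (G1), the first route gives the left side of the lemma. Summing (7) over the countably many possible intermediate sections, the second route gives the right side. ∎

It follows that $R^{ij}_\omega\mathcal A=\mathcal AR^{ij}_\omega$. On the range of $\mathcal A$, we also have $R^{ij}_{\mathbf b}=R^{ij}_\omega$ almost surely, and hence $R^{ij}_\omega R^{jl}_\omega=R^{il}_\omega$.

**Lemma 9.** There are nonnegative $v_j,w_j\in L^1(\Omega)$, with $v_1\ne0$, that have the following property. For every $\epsilon>0$ there is an invariant set $\mathcal R\subseteq B^k$ with $\lambda_B(\mathcal R)>0$ such that, for $\mathbf b\in\mathcal R$ and all $i,j,m$,
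$$|R^{ij}_{\mathbf b}v_j(m)-v_i(b_i,m)|\le\epsilon,\tag{8}$$
$$|R^{21}_{\mathbf b}v_j(m)-w_j(b_2,m)|\le\epsilon,\qquad|R^{12}_{\mathbf b}w_j(m)-v_j(b_1,m)|\le\epsilon.\tag{9}$$

*Proof.* Let $v=\mathcal Au$, where $u$ is integrable and strictly positive. Relations of $\lambda_{\mathbf b}$ are relations of almost every $\lambda_c$ above $\mathbf b$. So $v(b_1,\cdot)$ is almost surely positive on $M^1_{\mathbf b}\setminus\{0\}$. Hence $R_\omega^{11}v\ne0$ for a set of $\omega$ of positive measure.

The operator $R_\omega^{11}$ multiplies by the conditional probability that $m\in M^1_{\mathbf b}$. Under $\omega$, let $\mathbf b'$ be the base of column 1, and let $(m_i)$ be a relation of $\lambda_{\mathbf b'}$ with $R^{11}_\omega v(b_1',m_1)>0$. By Lemma 8, $m_1\in M^1_{\mathbf b_1}$. By Lemma 6(b), $m_j\in M^1_{\mathbf b_j}$. By (G1), the multiplier at $(b'_j,m_j)$ therefore equals $1$.

Since $\mathbf b'$ has law $\int\omega'_B\,d\Pi(\omega')$, we conclude that for almost every $(\omega,\omega')$,
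$$R^{11}_\omega R^{j1}_{\omega'}R^{11}_\omega v=R^{j1}_{\omega'}R^{11}_\omega v.\tag{10}$$

Fix a typical $\omega_0$ with $R^{11}_{\omega_0}v\neq0$, and write $R^{ij}=R^{ij}_{\omega_0}$. The tuple $(R^{ij})$ lies in the support of the law of $(R^{ij}_\omega)$ in the strong operator topology. So (10) holds with $\omega=\omega'=\omega_0$.

Put $v_j=R^{j1}v$ and $w_j=R^{21}v_j$. These functions lie in the range of $\mathcal A$, and
$$R^{ij}v_j=v_i,\qquad R^{21}v_j=w_j,\qquad R^{12}w_j=R^{11}v_j=v_j .$$
By (6) and $R^{ij}_\omega\mathcal A=\mathcal AR^{ij}_\omega$, these identities hold within $\epsilon$ in $L^\infty$, with $R_\omega$ in place of $R$, for a set of $\omega$ of positive measure. Lemma 8 gives (8) and (9) almost surely for each such $\omega_B$. As $\omega_B$ is invariant, we may take $\mathcal R$ to be the set of $\mathbf b$ whose whole orbit satisfies (8) and (9). ∎

### 7.3. The sets $V_j(y)$

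We have $\sum_mv_1(b,m)<\infty$ almost surely. So we can choose $\alpha>10\epsilon>0$ such that, with positive probability,

$(*)$ $v_1(b,\cdot)$ exceeds $\alpha$ somewhere and takes no value within $5\epsilon$ of $\alpha$.

Fix the corresponding set $\mathcal R$. By ergodicity, each one-coordinate marginal of $\lambda_B|_{\mathcal R}$ is a constant multiple of the measure on $B$.

For typical $b$ and $y\in\mathbb Z$, put
$$v_j^y(m)=v_j(T^y(b,m)),\qquad V_j(y)=\{m\in M_b\setminus\{0\}:v^y_j(m)>\alpha\}.$$
Choose any typical $\mathbf b\in\mathcal R$ with $b_1=b$. By (9), all the sets $V_j(y)$ lie in the single orthonormal group $M=M^1_{\mathbf b}$. Call $(j,y)$ *separated* if $v_j^y$ takes no value within $4\epsilon$ of $\alpha$.

*The maps $\tau_a$.* Let $K(b_1,b_2)$ be the bounded density of the first two coordinates of $\lambda_B|_{\mathcal R}$. As an operator, $K$ is Hilbert–Schmidt and commutes with $T$. By ergodicity, for almost every $b$,
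$$\int K(b,b')K(T^ab,b')\,db'=\operatorname{tr}(T^aKK^*).$$
This function of $a$ is almost periodic and positive at $0$. So it is positive on a Bohr set $U(\rho)$, with $\rho$ as small as Section 6 requires.

For $a\in U(\rho)$ there are therefore two points of $\mathcal R$ of the forms $(b,b',\dots)$ and $(T^ab,b',\dots)$. Follow relations from $b$ to $b'$, then from $b'$ to $T^ab$, and then apply $T^{-a}$. This defines an isomorphism $\tau_a$ between subgroups of $\mathcal U_b$.

By (9), for all $j$ and $y$, its domain contains $\{v_j^y>2\epsilon\}$, its range contains $\{v_j^{y+a}>2\epsilon\}$, and
$$|v_j^{y+a}(\tau_am)-v_j^y(m)|\le2\epsilon .$$
Suppose that $(j,y_0)$ is separated. For $y\in U(\rho)$, the map $\tau_y$ shows that $v_j^{y_0+y}$ takes no value within $2\epsilon$ of $\alpha$. Consequently
$$\tau_aV_j(y_0+y)=V_j(y_0+y+a)\qquad\text{for }y,a\in U(\rho).\tag{11}$$

*The set $D$.* Suppose that $\mathbf b\in\mathcal R$ and that $b_1$ satisfies $(*)$. By (8), no $v_j(b_j,\cdot)$ takes a value within $4\epsilon$ of $\alpha$, and relations give bijections between the sets $\{v_j(b_j,\cdot)>\alpha\}$.

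There are only countably many ways to list these sets by sections. So there are sets $B_j\subseteq B$ and unimodular functions $\chi_{j,1},\dots,\chi_{j,s}$ on $X$ such that:

- over each point of $B_j$, separation holds and the $\chi_{j,r}$ list $\{v_j>\alpha\}$;
- over a subset of $\prod_jB_j$ of positive $\lambda_B$-measure, each product $\prod_j\chi_{j,r}(x_j)$ is a function of $\mathbf b$.

By martingale convergence, there are a rectangle $J\subseteq\prod_j B_j$ and unimodular constants $z_r$ with
$$\int1_J(\mathbf b)\Big(1-\sum_r\Big|\prod_j\chi_{j,r}(x_j)-z_r\Big|^2\Big)\,d\lambda_X>0 .$$
The integrand is a finite sum of product functions. So its integral against $\lambda^n_X$ is positive for all $n$ in a large set $D$.

For $n\in D$, ergodicity gives, for almost every $b$, an integer $y_n$ such that the corresponding fibre integral over $T^{y_n}b$ is positive. Then every $(j,y_n+L_jn)$ is separated, and each of the $s$ products has nonzero mean. These products lie in the orthonormal group $M$, so they are constant. Thus the sets $V_j(y_n+L_jn)$ are matched.

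Pass to a large subset of $D$ on which $y_n\theta$ and $n\theta$ each vary within a sufficiently small ball. Fix $n_0$ in it. Replace $D$ by $D-n_0$, and replace $V_j(y)$ by $V_j(y_{n_0}+L_jn_0+y)$. Then (11) gives hypothesis (i) of Lemma 7. Applying the maps $\tau_a$ to the matchings just found gives hypothesis (ii).

By Lemma 7, for almost every $b$ the solutions of (3) have positive lower density. This conclusion is unaffected by undoing the shift in $y$.

### 7.4. The contradiction

The system $X\times_BX$ is ergodic and weakly mixing over $B$. By (FZ), its distal factor $Z_\infty$ lies in $B$. So (HK), applied to the forms $\iota\cdot h$, shows that
$$\Big\|\mathbb E\Big(\prod_\iota T^{\iota\cdot h}f_\iota\,\Big|\,B\Big)\Big\|_2^2\to0\quad\text{in density in }h,$$
whenever the $f_\iota$ are bounded and $\mathbb E(f_\iota|B)=0$.

The elements of $V_1(0)$ have mean zero on $X_b$. Outside a set of $b$ of arbitrarily small measure, they are values of finitely many fixed sections. A relation (3) among these sections makes the corresponding conditional expectation have modulus $1$.

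Hence the probability of (3), which does not depend on $y$, tends to zero in density in $h$. By Fatou's lemma, for almost every $b$ the solutions of (3) have lower density zero. This contradicts Section 7.3 and proves Theorem 4. ∎
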